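\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\BL}{BL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Mah}{Mah}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Thue--Mahler equations of large degree: a local approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of solutions of the Thue--Mahler equation attached to a binary form of degree $k$ and a set of $s$ primes. Our method treats the linear factors of the form as a Brascamp--Lieb datum over each $p$-adic field, and measures solutions against its extremizer. We bound the number of solutions by $k^{O(1+s/k)}$, and by $O(k(s+1))$ when $s+1\leq k^{1/4}$; earlier bounds have the shape $(Ck)^{s+1}$. In particular, for each fixed $s$, the largest possible number of solutions grows linearly with the degree.
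\end{abstract}

\section{Introduction}

Let $F\in\Z[X,Y]$ be a binary form of degree $k\geq3$ with nonzero discriminant, and let $S$ be a set of $s\geq0$ primes. How many coprime pairs $(x,y)\in\Z^2$ can satisfy the \emph{Thue--Mahler equation}
\begin{equation}\label{eq:TM}
F(x,y)=\pm\prod_{p\in S}p^{z_p},\qquad z_p\in\Z_{\geq0}?
\end{equation}
We identify $(x,y)$ with $(-x,-y)$, and write $N(F,S)$ for the number of solutions. The irreducible form $\prod_{j=1}^k(X-jY)-Y^k$ has the solutions $(1,1),\ldots,(k,1)$. Thus, whatever $S$ may be, no general bound can grow more slowly than $k$.

Mahler~\cite{Mahler} showed that $N(F,S)$ is finite, and Evertse~\cite{Ev84} gave the first bound independent of the coefficients:
\begin{equation}\label{ineq:evertse}
N(F,S)\leq2\cdot7^{k^3(2s+3)}.
\end{equation}
For irreducible $F$, Bombieri and Schmidt~\cite{BS} proved that $F(x,y)=m$ has $O(k^{1+\omega(m)})$ coprime solutions, where $\omega(m)$ counts the distinct prime factors of $m$. This gives the correct order $O(k)$ when $s=0$. For general $s$ and irreducible $F$ of degree at least $6$, Bombieri~\cite{Bo} obtained $(12k)^{12(s+1)}$. Evertse~\cite{Ev97} improved this to $(5\cdot10^6k)^{s+1}$, which is the best bound of which we are aware.

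So the known upper bounds have degree at least $s+1$ in $k$, while the example is linear. This leaves open the order of growth in $k$ already for one prime, and also whether the base of the exponential in $s$ must grow with $k$. We answer both questions.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that the following hold for all $F$ and $S$ as above.
\begin{itemize}
\item[(a)] $N(F,S)\leq k^{C(1+s/k)}$.
\item[(b)] If $s+1\leq k^{1/4}$, then $N(F,S)\leq Ck(s+1)$.
\end{itemize}
Consequently, after enlarging $C$,
\begin{equation}\label{ineq:unified}
N(F,S)\leq k\,(s+2)^C\,k^{Cs/k}.
\end{equation}
\end{theorem}

For fixed $s$, the maximum of $N(F,S)$ over forms of degree $k$ therefore has order exactly $k$. Moreover, the base $k^{C/k}$ of the exponential in $s$ tends to $1$ as $k\to\infty$. We do not compute $C$, and we gain nothing when $k$ is bounded. In that range, Erd\H{o}s, Stewart and Tijdeman~\cite{EST} showed that $N(F,S)$ can exceed every fixed power of $s$, so the last factor in~\eqref{ineq:unified} cannot simply be deleted.

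\subsection{Discussion of the approach}

The classical arguments sort solutions by the root of $F$ nearest to them at each place in $S\cup\{\infty\}$. This is the source of the factor $k^{s+1}$. We record the nearest root at only $O(1+s/k)$ places, and so must be sure that nothing is lost at the others. That is delicate for solutions which are small compared with $F$, because the roots may cluster badly at the primes dividing the discriminant.

Our choice of local norms draws in part on Johnsrude~\cite{Jo}, who proves inequalities over $\Z$ by embedding the integers in $\Q_p$ and applying Brascamp--Lieb theory there. Two features of that work matter here. One is the role of the rank conditions modulo $p$. The other is that finite linear Brascamp--Lieb inequalities over a non-Archimedean field are always extremized by a lattice. The $k$ linear factors of $F$, each with exponent $2/k$, satisfy the scaling and rank conditions of~\cite{BCCT}. In~\cite{Jo}, one avoids the primes at which the rank conditions fail after reduction. Our primes are prescribed, but we may change the lattice, and relative to the extremal lattice the rank conditions survive reduction at \emph{every} prime. We then decompose each local distance into scales, and add the local estimates using the product formula. The outcome is a gap principle for $k$ solutions at once, valid for small and large solutions alike.

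Several other ingredients have a history. The extremal norm at infinity is Julia's covariant, as developed in~\cite{SC}, and its $p$-adic counterpart is an instance of semistable reduction (cf.~\cite{Bu}). The quadratic form in Section~\ref{sec:gap} is the adelic energy pairing of~\cite{BR,FRL}. Its use as a gap principle is in the spirit of Mumford~\cite{Mu}. In that vein, Yu, Yuan and Zhou~\cite{YYZ} bound the rational points on a curve by an exponential in the rank whose base tends to $1$ with the genus. For the equation $F(x,y)=m$, Stewart~\cite{St} showed that it can suffice to work with a divisor of $m$ of size about $m^{2/k}$. Our treatment of large solutions follows~\cite{BS} and the usual proof of Roth's theorem. Lastly, we understand that nested residue classes were played against the product formula in the 2026 solution of Problem 126 of~\cite{Bl}, and this influenced our argument.

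\subsection{Intermediate results}

We first fix terminology. Write $\Sigma=S\cup\{\infty\}$ and $\sigma=s+1$. For a place $v$ of $\Q$, let $\C_v$ be the completion of an algebraic closure of $\Q_v$, with its usual absolute value $|\cdot|_v$. Put $\eps_\infty=1$, and $\eps_v=0$ for finite $v$. The notation $A\lesssim B$ means that $A\leq CB$ with $C$ absolute, and $x_+=\max(x,0)$.

For $z,z'\in\C_v^2$, write $z\wedge z'=z_1z_2'-z_2z_1'$. We factor
\[
F(z)=\prod_{j=1}^k(z\wedge\beta_{j,v}),\qquad\beta_{j,v}\in\C_v^2,
\]
and call the $\beta_{j,v}$ the \emph{roots at $v$}. Roots and solutions will also be regarded as points of $\PP^1(\C_v)$. No solution is a root.

\begin{definition}[Admissible norm]
The \emph{standard norm} $\|\cdot\|_v^0$ on $\C_v^2$ is the Euclidean norm if $v=\infty$, and the max-norm otherwise. A norm is \emph{admissible} if it has the form $\|z\|_v=\|gz\|_v^0$ with $g\in\mathrm{SL}_2(\C_v)$. For such a norm, we put
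\[
d_v(z,z')=\frac{|z\wedge z'|_v}{\|z\|_v\|z'\|_v},\qquad\kappa_v(z,z')=-\log d_v(z,z')\in[0,+\infty].
\]
\end{definition}

The function $d_v$ is a metric on $\PP^1(\C_v)$, and an ultrametric if $v$ is finite. Hence
\begin{equation}\label{ineq:triangle}
\kappa_v(z,z'')\geq\min\big(\kappa_v(z,z'),\kappa_v(z',z'')\big)-\eps_v\log2.
\end{equation}
Our local result is the following.

\begin{theorem}[Extremal norms separate the roots]\label{thm:balanced}
For each place $v$ there is an admissible norm with the following property, for every $z\in\PP^1(\C_v)$. If $v$ is finite, at most $k/2$ roots $\beta$ satisfy $d_v(z,\beta)<1$. If $v=\infty$, at most $2k/3$ roots $\beta$ satisfy $d_v(z,\beta)\leq1/2$.
\end{theorem}

Outside Section~\ref{sec:local}, we use these norms for $v\in\Sigma$, and the standard norms for $v\notin\Sigma$.

\begin{definition}[Depth and weight]
The \emph{depth} $\lambda(a)$ and \emph{weight} $w(a)$ of a solution $a$ are defined by
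\[
\lambda_v(a)=\max_j\kappa_v(a,\beta_{j,v}),\qquad\lambda(a)=\sum_{v\in\Sigma}\lambda_v(a),\qquad w(a)=\frac1k\sum_{v\in\Sigma}\sum_{j=1}^k\kappa_v(a,\beta_{j,v}).
\]
Note that $w(a)\leq\lambda(a)\leq kw(a)$.
\end{definition}

Our global result says that $n$ solutions can share only a proportion $O(1/n)$ of their depth.

\begin{theorem}[Gap principle]\label{thm:gap}
There is an absolute constant $C_1$ with the following property. Suppose $k\geq5$, and let $A$ be a set of $n$ solutions, where $2\leq n\leq k$. For each $v\in\Sigma$, let $z_v\in\PP^1(\C_v)$ and $u_v\geq0$ be such that $\kappa_v(a,z_v)\geq u_v$ for all $a\in A$. Then
\[
\sum_{v\in\Sigma}(u_v-2\eps_v)_+\leq\frac{C_1}{n}\Big(1+\max_{a\in A}\lambda(a)\Big).
\]
\end{theorem}

\subsection{Overview of the manuscript}
\begin{itemize}
\item Section~\ref{sec:local} constructs the extremal norms and proves Theorem~\ref{thm:balanced}.
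\item Section~\ref{sec:caps} decomposes $\kappa_v$ into scales.
\item Section~\ref{sec:gap} combines the places and proves Theorem~\ref{thm:gap}.
\item Section~\ref{sec:large} confines the weights of solutions to a few ranges.
\item Section~\ref{sec:count} proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:applications} treats Thue equations, and prime factors of sums.
\item Section~\ref{sec:appendix}, the Appendix, proves the form of Roth's argument used in Section~\ref{sec:large}.
\end{itemize}

\section{Existence of extremizers: the local theory}\label{sec:local}

In this section, we prove Theorem~\ref{thm:balanced}. General existence theorems for extremizers are in~\cite{Jo} and~\cite{BCCT}, but our datum is simple enough to treat directly. We omit the subscript $v$.

\begin{proof}[Proof of Theorem~\ref{thm:balanced}, finite places]
Let $\K$ be a finite extension of $\Q_v$ over which $F$ splits, and take $\beta_j\in\K^2$. Write $\mathcal O$ for its ring of integers, $\varpi$ for a uniformizer, and $q$ for the size of the residue field. Normalize Haar measures so that $\mathcal O$ and $\mathcal O^2$ have volume $1$. With $L_j(z)=z\wedge\beta_j$, define for each $\mathcal O$-lattice $G\subseteq\K^2$
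\[
\BL(G)=\frac{\vol(G)}{\prod_{j=1}^k\vol(L_jG)^{2/k}}.
\]
For $i\neq j$, the map $(L_i,L_j)$ is invertible and carries $G$ into $L_iG\times L_jG$. So $\vol(G)\leq c\vol(L_iG)\vol(L_jG)$, with $c$ independent of $G$. Multiplying over the pairs $(1,2),(2,3),\ldots,(k,1)$ shows that $\BL$ is bounded. Its values are integer powers of $q^{1/k}$, so it has a maximizer $G$.

Rescale each $\beta_j$ to lie in $G\setminus\varpi G$; this only multiplies $\BL$ by a constant. Suppose that $l$ of the roots span the same line in $G/\varpi G$, and let $G'\subseteq G$ be the preimage of that line. Then $\vol(G')=q^{-1}\vol(G)$. We have $L_jG'\subseteq\varpi L_jG$ for these $l$ roots, and $L_jG'\subseteq L_jG$ for the others. Hence
\[
\BL(G)\geq\BL(G')\geq q^{2l/k-1}\BL(G),
\]
which gives $l\leq k/2$. This is the rank condition over the residue field.

Choose $g_0\in\mathrm{GL}_2(\K)$ with $g_0G=\mathcal O^2$, and use the norm given by $g=g_0/\sqrt{\det g_0}$. Two roots are at distance less than $1$ exactly when they span the same line in $G/\varpi G$. Since $d$ is an ultrametric, the claim follows.
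\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}, the infinite place]
Consider $\Psi(g)=\sum_j\log\|g\beta_j\|^0$ on $\mathrm{SL}_2(\C)$. Suppose $g$ has singular values $R\geq R^{-1}$. The roots are distinct, so all but at most one of them stay a fixed distance from the direction most contracted by $g$. Thus $\Psi(g)\geq(k-2)\log R-O_F(1)$, and $\Psi$ has a minimizer $g$. We use the corresponding norm.

Put $y_j=g\beta_j/\|g\beta_j\|^0$. Differentiating $\Psi(e^{\tau H}g)$ at $\tau=0$ gives $\sum_j\langle Hy_j,y_j\rangle=0$ for every traceless Hermitian $H$. Take $H=I-2yy^*$ with $y=gz/\|gz\|^0$. Then $\langle Hy_j,y_j\rangle=2d(z,\beta_j)^2-1$, so $\sum_jd(z,\beta_j)^2=k/2$. If $l$ roots lie within distance $1/2$ of $z$, then $k/2\leq l/4+(k-l)$. That is, $l\leq2k/3$.
\end{proof}

\section{Geometry of the projective line}\label{sec:caps}

In this section, we express $\kappa_v(z,z')$ as the measure of the family of neighborhoods containing both $z$ and $z'$.

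\begin{definition}[Caps]
Let $v\in\Sigma$ be finite. For each $u>0$, the condition $\kappa_v(z,z')>u$ is an equivalence relation on $\PP^1(\C_v)$. A \emph{cap} is a level $u$ together with one of its equivalence classes. The measure $\ell_v$ on caps is Lebesgue measure in $u$, with counting measure on the classes.

For $v=\infty$, identify $\PP^1(\C)$ with the unit sphere so that points at angle $\theta$ have $d_\infty=\sin(\theta/2)$. A \emph{cap} is an open spherical disc, with center $c$ and angular radius $\varrho\in(0,\pi/2)$. Writing $dc$ for surface area, we put
\[
d\ell_\infty=\frac{dc\,d\varrho}{\pi\sin^3\varrho}.
\]
For a cap $\cc$ at any place, $k(\cc)$ denotes the number of roots in $\cc$.
\end{definition}

We will only integrate over caps that meet a given finite set. Part (a) of the next lemma at $v=\infty$ is a form of the Crofton formula for hyperbolic $3$-space.

\begin{lemma}[Decomposition into scales]\label{lem:caps}
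Let $v\in\Sigma$.
\begin{itemize}
\item[(a)] If $z\neq z'$, then $\ell_v\{\cc:z,z'\in\cc\}=\kappa_v(z,z')$.
\item[(b)] If $a$ is a solution, then $\ell_v\{\cc:a\in\cc,\ k(\cc)\geq1\}\lesssim\lambda_v(a)+\eps_v$.
\item[(c)] If $A$ is a finite nonempty set with $\kappa_v(a,z)\geq u$ for all $a\in A$, then
\[
\ell_v\{\cc:A\subseteq\cc,\ k(\cc)\leq2k/3\}\gtrsim(u-2\eps_v)_+.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $v$ is finite. Then (a) and (b) are immediate. For (c), the class of $z$ at any level in $(0,u)$ contains $A$, and contains at most $k/2$ roots by Theorem~\ref{thm:balanced}.

Now let $v=\infty$. For (a), let $\mathcal A(\varrho,\theta)$ be the area common to two discs of radius $\varrho$ whose centers are at angle $\theta<2\varrho$. For $z,z'$ at angle $\theta$, the measure in question is
\[
I(\theta)=\frac1\pi\int_{\theta/2}^{\pi/2}\frac{\mathcal A(\varrho,\theta)}{\sin^3\varrho}\,d\varrho.
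\]
The common chord of the two discs has half-length $\phi$, where $\cos\varrho=\cos(\theta/2)\cos\phi$. When one disc is rotated away from the other, the common area decreases at the rate given by the flux of the rotation through this chord. So $\partial_\theta\mathcal A=-\int_{-\phi}^{\phi}\cos\psi\,d\psi=-2\sin\phi$. Substituting $x=\cot\varrho$, we find
\[
I'(\theta)=-\frac2\pi\int_0^{\cot(\theta/2)}\sqrt{1-x^2\tan^2(\theta/2)}\,dx=-\frac12\cot(\theta/2).
\]
Since $I(\pi)=0$, we obtain $I(\theta)=-\log\sin(\theta/2)$.

For (b), a cap containing both $a$ and a root has $\varrho\geq\varrho_0:=e^{-\lambda_\infty(a)}$. The caps of such radii that contain $a$ have measure
\[
\int_{\varrho_0}^{\pi/2}\frac{2(1-\cos\varrho)}{\sin^3\varrho}\,d\varrho\lesssim1+\log(1/\varrho_0).
\]

For (c), we may assume $u>2$. The set $A$ lies within angle $\varrho_1=\pi e^{-u}<1/2$ of $z$. Consider the caps with $2\varrho_1<\varrho<1$ whose center is within angle $\varrho/2$ of $z$. Each contains $A$. Each also lies within distance $\sin(1/2)<1/2$ of its center, and so contains at most $2k/3$ roots. Their total measure is
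\[
\int_{2\varrho_1}^1\frac{2(1-\cos(\varrho/2))}{\sin^3\varrho}\,d\varrho\gtrsim\log\frac1{2\varrho_1}\geq u-2.\qedhere
\]
\end{proof}

\section{The gap principle: from local to global}\label{sec:gap}

In this section, we prove Theorem~\ref{thm:gap}. For a primitive vector $a\in\Z^2$, write
\[
h(a)=\sum_{v\in\Sigma}\log\|a\|_v,\qquad\text{and put}\qquad\eta=\frac1k\sum_{v\in\Sigma}\sum_{j=1}^k\log\|\beta_{j,v}\|_v.
\]

\begin{lemma}[Consequences of the product formula]\label{lem:product}
For non-proportional primitive vectors $a,a'\in\Z^2$,
\begin{equation}\label{eq:pair}
\sum_{\text{all }v}\kappa_v(a,a')=h(a)+h(a').
\end{equation}
Every solution $a$ satisfies $w(a)=h(a)+\eta$. Finally,
\begin{equation}\label{ineq:disc}
\sum_{v\in\Sigma}\sum_{i\neq j}\kappa_v(\beta_{i,v},\beta_{j,v})\leq2k(k-1)\eta.
\end{equation}
In particular $\eta\geq0$, and $h(a)\leq w(a)$ for every solution $a$.
\end{lemma}

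\begin{proof}
For~\eqref{eq:pair}, apply the product formula to $a\wedge a'$, noting that $\|a\|_v=\|a'\|_v=1$ for $v\notin\Sigma$. The formula for $w(a)$ is a rearrangement of $\prod_{v\in\Sigma}|F(a)|_v=1$. For~\eqref{ineq:disc}, the product $\prod_{i\neq j}(\beta_{i,v}\wedge\beta_{j,v})$ is the discriminant of $F$ up to sign, and every nonzero integer $m$ has $\prod_{v\in\Sigma}|m|_v\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For a cap $\cc$, write $n(\cc)=\#(A\cap\cc)$, and abbreviate $\alpha=n(\cc)/n$ and $\mu=k(\cc)/k$. Define
\begin{align}
Q(\cc)&=\frac{n(\cc)(n(\cc)-1)}{n(n-1)}-2\alpha\mu+\frac{k(\cc)(k(\cc)-1)}{k(k-1)}\label{eq:Q1}\\
&=(\alpha-\mu)^2-\frac{\alpha(1-\alpha)}{n-1}-\frac{\mu(1-\mu)}{k-1}.\label{eq:Q2}
\end{align}
The three terms of~\eqref{eq:Q1} count pairs of distinct points in $\cc$, so Lemma~\ref{lem:caps}(a) evaluates their integrals. Let $\bar h$ be the average of $h$ over $A$. By Lemma~\ref{lem:product},
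\begin{equation}\label{ineq:energy}
\sum_{v\in\Sigma}\int Q\,d\ell_v\leq2\bar h-2(\bar h+\eta)+2\eta=0.
\end{equation}

We now bound $Q$ from below. If $n(\cc)=0$ or $k(\cc)=0$, then $Q\geq0$ by~\eqref{eq:Q1}. Otherwise $\alpha\geq1/n$. Using~\eqref{eq:Q2}, $n\leq k$, and $\mu\leq\alpha+|\alpha-\mu|$, we get
\[
Q\geq(\alpha-\mu)^2-\frac{|\alpha-\mu|}{n-1}-\frac{2\alpha}{n-1}\geq-\frac1{4(n-1)^2}-\frac{2\alpha}{n-1}\geq-\frac{5\alpha}{n}.
\]
On the other hand, if $A\subseteq\cc$ and $\mu\leq2/3$, then since $k\geq5$,
\[
Q=(1-\mu)\Big(1-\mu-\frac{\mu}{k-1}\Big)\geq\frac1{18}.
\]
Inserting these bounds in~\eqref{ineq:energy} gives
\[
\frac1{18}\sum_{v\in\Sigma}\ell_v\{\cc:A\subseteq\cc,\ k(\cc)\leq2k/3\}\leq\frac5n\cdot\frac1n\sum_{a\in A}\sum_{v\in\Sigma}\ell_v\{\cc:a\in\cc,\ k(\cc)\geq1\}.
\]
Apply Lemma~\ref{lem:caps}(c) on the left and Lemma~\ref{lem:caps}(b) on the right.
\end{proof}

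\section{Solutions of large weight}\label{sec:large}

In this section, we show that solutions which approach prescribed roots have their weights in a few ranges. We begin by discarding a bounded number of solutions.

By~\eqref{eq:pair}, two solutions of weight less than $12$ have $\kappa_\infty<24$. They are thus uniformly separated on the sphere, and there are $O(1)$ of them. Again by~\eqref{eq:pair}, at most one solution has $h<0$. Discard all of these. If fewer than three solutions remain, then $N(F,S)\lesssim1$ and there is nothing to prove. Otherwise, let $b_0,b_1,b_2$ be three remaining solutions of least weight, let $W=\max_iw(b_i)$, and let $\mathcal X$ be the set of all other remaining solutions. Then
\[
N(F,S)=\#\mathcal X+O(1),\qquad W\geq\max(12,\eta),\qquad0\leq h(b_i)\leq W,
\]
and $w(a)\geq W$ for all $a\in\mathcal X$.

\begin{lemma}[Large solutions are deep]\label{lem:deep}
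If $a\in\mathcal X$ and $w(a)\geq2kW$, then $\lambda(a)\geq kw(a)/2$.
\end{lemma}

\begin{proof}
Let $\beta$ be a root nearest to $a$ at $v$. By~\eqref{ineq:triangle}, every other root $\beta'$ has $\kappa_v(a,\beta')\leq\kappa_v(\beta,\beta')+\eps_v\log2$. Summing over $\beta'$ and $v\in\Sigma$, and using~\eqref{ineq:disc},
\[
kw(a)\leq\lambda(a)+k(k-1)\eta+k\leq\lambda(a)+k^2W.\qedhere
\]
\end{proof}

To apply Roth's method, we need a coordinate in which weights are ordinary heights. We use the cross-ratio
\[
\xi(z)=\frac{(z\wedge b_0)(b_2\wedge b_1)}{(z\wedge b_1)(b_2\wedge b_0)}.
\]
Let $f\in\Z[T]$ be a primitive polynomial of degree $k$ whose zeros are the images of the roots of $F$ under $\xi$. We write $\hgt(x)=\sum_v\log^+|x|_v$ for the Weil height of $x\in\Q$, and $\Mah(f)$ for the Mahler measure of $f$.

\begin{lemma}[Change of coordinate]\label{lem:coordinate}
The following hold.
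\begin{itemize}
\item[(a)] $|\hgt(\xi(a))-w(a)|\leq5W$ for all $a\in\mathcal X$.
\item[(b)] $\log\Mah(f)\leq3kW$.
\item[(c)] There are $\delta_v\geq0$ with $\sum_{v\in\Sigma}\delta_v\leq3kW$ and the following property. If $a\in\mathcal X$, and $\beta$ is a root at $v\in\Sigma$ with $\kappa_v(a,\beta)>\delta_v$, then
\[
\log|\xi(a)-\xi(\beta)|_v\leq\delta_v-\kappa_v(a,\beta).
\]
\end{itemize}
\end{lemma}

\begin{proof}
At every place, we have
\begin{equation}\label{eq:xi}
\log|\xi(z)|_v=\kappa_v(z,b_1)-\kappa_v(z,b_0)+\kappa_v(b_0,b_2)-\kappa_v(b_1,b_2).
\end{equation}
In particular,
\begin{equation}\label{ineq:xi}
\log^+|\xi(z)|_v\leq\kappa_v(z,b_1)+\kappa_v(b_0,b_2).
\end{equation}

(a): Summing~\eqref{ineq:xi} over all $v$ and using~\eqref{eq:pair} gives $\hgt(\xi(a))\leq h(a)+3W$. In the other direction, by~\eqref{ineq:triangle}, one of $\kappa_v(a,b_0)$ and $\kappa_v(a,b_1)$ is at most $\kappa_v(b_0,b_1)+\eps_v\log2$. In either case,
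\[
\log^+|\xi(a)|_v\geq\kappa_v(a,b_1)-\kappa_v(b_0,b_1)-\kappa_v(b_1,b_2)-\eps_v\log2.
\]
Indeed, in the first case this follows from~\eqref{eq:xi}, and in the second the right side is nonpositive. Summing gives $\hgt(\xi(a))\geq h(a)-3W-\log2$. Finally, $w(a)-W\leq h(a)\leq w(a)$.

(b): By Gauss's lemma, $\log\Mah(f)=\sum_v\sum_j\log^+|\xi(\beta_{j,v})|_v$. If $v\notin\Sigma$, then $|F(b_1)|_v=1$ and $\prod_j\|\beta_{j,v}\|_v\leq1$, so $\kappa_v(\beta_{j,v},b_1)=0$ for every $j$. Hence~\eqref{ineq:xi} gives
\[
\log\Mah(f)\leq kw(b_1)+k\big(h(b_0)+h(b_2)\big)\leq3kW.
\]

(c): Put $\delta_v=2\lambda_v(b_1)+\kappa_v(b_0,b_2)+\eps_v\log2$. These sum to at most $2kW+2W+1\leq3kW$. From the identity
\[
\xi(a)-\xi(\beta)=\frac{(a\wedge\beta)(b_0\wedge b_1)(b_2\wedge b_1)}{(a\wedge b_1)(\beta\wedge b_1)(b_2\wedge b_0)}
\]
we get
\[
\log|\xi(a)-\xi(\beta)|_v\leq-\kappa_v(a,\beta)+\kappa_v(a,b_1)+\kappa_v(\beta,b_1)+\kappa_v(b_0,b_2).
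\]
If $\kappa_v(a,\beta)>\delta_v$, then~\eqref{ineq:triangle} forces $\kappa_v(a,b_1)\leq\kappa_v(\beta,b_1)+\eps_v\log2$. Since $\kappa_v(\beta,b_1)\leq\lambda_v(b_1)$, the claim follows.
\end{proof}

\begin{proposition}[Few ranges of weights]\label{prop:ranges}
Let $2\leq r\leq k$ be an integer, and put $\Lambda=(32k)^{2^r}$. For each $v\in\Sigma$, fix a root $\beta_v$ and a number $\gamma_v\geq0$, with $\sum_v\gamma_v\geq130k^{1/r}$. Then the weights of the solutions $a\in\mathcal X$ satisfying
\[
\kappa_v(a,\beta_v)\geq\gamma_vw(a)\qquad\text{for all }v\in\Sigma
\]
can be covered by $r$ intervals of the form $[X,\Lambda^2X]$.
\end{proposition}

\begin{proof}
Suppose not. Choosing greedily, we find such solutions $a_1,\ldots,a_r$ with $w(a_1)>\Lambda^2W$ and $w(a_{i+1})>\Lambda^2w(a_i)$. Put $\xi_i=\xi(a_i)$ and $B=3kW$. By Lemma~\ref{lem:coordinate}(a), $w(a_i)/2\leq\hgt(\xi_i)\leq2w(a_i)$. Hence $\hgt(\xi_1)\geq\Lambda B$ and $\hgt(\xi_{i+1})\geq\Lambda\hgt(\xi_i)$.

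Set $\gamma_v'=\frac12\big(\gamma_v-\delta_v/(\Lambda^2W)\big)$, and let $\Sigma'$ be the set of $v\in\Sigma$ with $\gamma_v'>0$. For $v\in\Sigma'$, we have $\kappa_v(a_i,\beta_v)-\delta_v\geq2\gamma_v'w(a_i)$, so Lemma~\ref{lem:coordinate}(c) gives
\[
\log|\xi_i-\xi(\beta_v)|_v\leq-\gamma_v'\hgt(\xi_i).
\]
But $\sum_{v\in\Sigma'}\gamma_v'\geq\frac12(130k^{1/r}-1)>64k^{1/r}$. In view of Lemma~\ref{lem:coordinate}(b), this contradicts Lemma~\ref{lem:roth} in the Appendix.
\end{proof}

\section{Counting the solutions}\label{sec:count}

In this section, we prove Theorem~\ref{thm:main}. For bounded $k$, both parts follow from~\eqref{ineq:evertse}, which holds for every form with at least three non-proportional linear factors. So we assume that $k$ exceeds a large absolute constant. A \emph{dyadic range} will mean an interval $[X,2X)$ with $X=2^iW$, $i\in\Z_{\geq0}$.

Every $a\in\mathcal X$ has $\lambda(a)\geq12$, and therefore
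\begin{equation}\label{ineq:half}
\sum_{v\in\Sigma}(\lambda_v(a)-2\eps_v)_+\geq\lambda(a)/2.
\end{equation}

\subsection{Arbitrarily many primes}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put $K=\max(3000,13C_1)$ and $t=\lceil K\sigma/k\rceil$. We may assume $k\geq K$, so that $t\leq\sigma$. A \emph{type} consists of nonnegative integers $(i_v)_{v\in\Sigma}$ with sum $t$, together with a root $\beta_v$ at each $v$ for which $i_v>0$. The number of types is at most
\[
\binom{\sigma+t-1}{t}k^t\leq\Big(\frac{2e\sigma}{t}\Big)^tk^t\leq k^{2t}.
\]
We say that $a\in\mathcal X$ has this type if
\begin{equation}\label{ineq:type}
\kappa_v(a,\beta_v)\geq2\eps_v+\frac{i_v\lambda(a)}{4\sigma}\qquad\text{whenever }i_v>0.
\end{equation}
Every $a\in\mathcal X$ has at least one type. Indeed, by~\eqref{ineq:half}, the integers $\lfloor4\sigma(\lambda_v(a)-2\eps_v)_+/\lambda(a)\rfloor$ have sum at least $2\sigma-\sigma\geq t$. We decrease them until their sum is $t$, and take $\beta_v$ to be a nearest root.

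Fix a type. Suppose that $k$ solutions of this type have depth in one dyadic range $[X,2X)$. Apply Theorem~\ref{thm:gap} with $n=k$, taking $u_v=2\eps_v+i_vX/(4\sigma)$ when $i_v>0$, and $u_v=0$ otherwise. We get
\[
\frac{KX}{4k}\leq\frac{tX}{4\sigma}\leq\frac{C_1(1+2X)}{k}\leq\frac{3C_1X}{k},
\]
contradicting the choice of $K$. So each dyadic range contains the depths of fewer than $k$ solutions of this type.

It remains to count the ranges that occur. Solutions with $w(a)<2kW$ have depth in $[W,2k^2W]$, which meets $O(\log k)$ ranges. For the other solutions, Lemma~\ref{lem:deep} and~\eqref{ineq:type} give $\kappa_v(a,\beta_v)\geq\gamma_vw(a)$, where
\[
\gamma_v=\frac{i_vk}{8\sigma},\qquad\sum_v\gamma_v\geq\frac K8\geq130e.
\]
Here $\beta_v$ is chosen arbitrarily when $i_v=0$. Thus Proposition~\ref{prop:ranges} applies with $r=\lceil\log k\rceil$, for which $k^{1/r}\leq e$ and $2^r\leq2k^{7/10}$. Since $w\leq\lambda\leq kw$, the depths of these solutions lie in $O(r2^r\log k)=O(k)$ dyadic ranges.

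Each type therefore has $O(k^2)$ solutions. As $t\leq2+Ks/k$, we conclude that
\[
N(F,S)\lesssim k^{2t+2}\leq k^{6+2Ks/k}.\qedhere
\]
\end{proof}

\subsection{Linear growth in the degree}

In this subsection we assume $\sigma\leq k^{1/4}$. Call $a\in\mathcal X$ \emph{close} if $\lambda(a)\geq k^{1/3}w(a)$, and \emph{remote} otherwise. By~\eqref{ineq:half}, we may attach to each close solution $a$ a pair $(v,\beta)$, consisting of a place $v\in\Sigma$ and a root $\beta$ at $v$, such that
\begin{equation}\label{ineq:attached}
\kappa_v(a,\beta)\geq2\eps_v+\frac{\lambda(a)}{2\sigma}.
\end{equation}

\begin{lemma}[Close solutions]\label{lem:close}
Each pair $(v,\beta)$ is attached to $O(1)$ close solutions.
\end{lemma}

\begin{proof}
Let $a\neq a'$ be two such solutions, with $w(a)\leq w(a')$. By~\eqref{ineq:triangle}, \eqref{ineq:attached} and~\eqref{eq:pair},
\[
\tfrac12k^{1/12}w(a)\leq\kappa_v(a,a')\leq h(a)+h(a')\leq2w(a').
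\]
So $w(a')\geq k^{1/24}w(a)$, as $k$ is large. It now suffices to cover the weights by $O(1)$ intervals of the form $[X,k^{O(1)}X]$. One such interval is $[W,2kW]$. If $w(a)\geq2kW$, then Lemma~\ref{lem:deep} gives
\[
\kappa_v(a,\beta)\geq\frac{kw(a)}{4\sigma}\geq\frac14k^{3/4}w(a)\geq130k^{1/2}w(a).
\]
By Proposition~\ref{prop:ranges} with $r=2$, two further intervals cover these weights.
\end{proof}

\begin{lemma}[Remote solutions]\label{lem:remote}
There are $O(\sigma^2k^{2/3}\log k)$ remote solutions.
\end{lemma}

\begin{proof}
We first show that a remote solution $a$ is near many roots at some place. Put $M=\lfloor k^{2/3}/4\rfloor$, and let $\theta_v$ be the $(M+1)$th largest of the numbers $\kappa_v(a,\beta_{j,v})$, $1\leq j\leq k$. Then
\[
kw(a)\leq M\lambda(a)+k\sum_{v\in\Sigma}\theta_v\leq\frac{kw(a)}4+k\sum_{v\in\Sigma}\theta_v.
\]
Since $w(a)\geq12$, it follows that $\sum_v(\theta_v-3\eps_v)\geq w(a)/2$. So $\theta_v\geq3\eps_v+w(a)/(2\sigma)$ for some $v\in\Sigma$.

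By Lemma~\ref{lem:deep}, remote solutions have weight less than $2kW$. We may thus split them into $O(\sigma\log k)$ classes, in each of which this place $v$ is fixed and the weight lies in one dyadic range $[X,2X)$. For $a$ in such a class, the set
\[
R(a)=\{\text{roots }\beta\text{ at }v:\ \kappa_v(a,\beta)\geq3\eps_v+X/(2\sigma)\}
\]
has more than $M$ elements. Choose a maximal subset $\mathcal Z$ of the class on which the sets $R(z)$ are pairwise disjoint. Then $\#\mathcal Z\leq4k^{1/3}$. Every $a$ in the class shares a root with some $z\in\mathcal Z$, and for that $z$ we have by~\eqref{ineq:triangle}
\[
\kappa_v(a,z)\geq2\eps_v+\frac X{2\sigma}.
\]

Suppose that $n$ members of the class satisfy this inequality with the same $z$, where $2\leq n\leq k$. Their depths are at most $2k^{1/3}X$, so Theorem~\ref{thm:gap} gives $X/(2\sigma)\leq3C_1k^{1/3}X/n$. That is, $n\leq6C_1\sigma k^{1/3}$. This bound is less than $k$, so it applies to the total number of members associated with $z$. Each class therefore has $O(\sigma k^{2/3})$ members, and the lemma follows.
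\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
There are $\sigma k$ pairs $(v,\beta)$. By Lemmas~\ref{lem:close} and~\ref{lem:remote},
\[
N(F,S)\lesssim\sigma k+\sigma^2k^{2/3}\log k\lesssim\sigma k.
\]
This proves (b). It also gives~\eqref{ineq:unified} when $s+1\leq k^{1/4}$. Otherwise $k^C\leq(s+1)^{4C}$, and~\eqref{ineq:unified} follows from (a).
\end{proof}

\section{Applications}\label{sec:applications}

In this section, we record two consequences. The first improves the bound $O(k^{1+\omega(m)})$ of~\cite{BS} for large $k$, with no hypothesis relating $m$ to the discriminant.

\begin{corollary}[Thue equations]
Let $m$ be a nonzero integer, and write $\omega=\omega(m)$. The equation $F(x,y)=m$ has at most $2k(\omega+2)^Ck^{C\omega/k}$ solutions in coprime integers. If $\omega+1\leq k^{1/4}$, it has $O(k(\omega+1))$ such solutions.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}, with $S$ the set of primes dividing $m$.
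\end{proof}

When the roots are rational, the number of solutions is even sublinear in the degree.

\begin{proposition}[Split forms]\label{prop:split}
Suppose that $F$ is a product of linear forms over $\Q$, and that $s+1\leq k^{1/4}$. Then $N(F,S)\lesssim(s+1)^2k^{2/3}\log k$.
\end{proposition}

\begin{proof}
As before, we may assume that $k$ is large. If there is any solution, the content of $F$ is composed of primes in $S$, and dividing by it does not change the solutions. So we may take $\beta_{j,v}=\beta_j$ to be primitive integer vectors, independent of $v$. Then $\sum_jh(\beta_j)=k\eta$. By~\eqref{eq:pair}, $h(\beta_i)+h(\beta_j)\geq0$ for $i\neq j$. Hence at most one $h(\beta_j)$ is negative, and it is at least $-k\eta/(k-2)$. It follows that $\sum_jh(\beta_j)_+\leq2k\eta\leq2kW$.

If $(v,\beta)$ is attached to a close solution $a$, then by~\eqref{ineq:attached} and~\eqref{eq:pair},
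\[
\frac{k^{1/3}w(a)}{2\sigma}\leq\kappa_v(a,\beta)\leq w(a)+h(\beta).
\]
Thus $h(\beta)\geq k^{1/3}W/(4\sigma)$. At most $8\sigma k^{2/3}$ roots satisfy this, so at most $8\sigma^2k^{2/3}$ pairs occur. Now apply Lemmas~\ref{lem:close} and~\ref{lem:remote}.
\end{proof}

\begin{corollary}[Prime factors of sums and of shifted products]
If $A$ and $B$ are sets of $n\geq3$ positive integers, then each of
\[
\prod_{a\in A,\,b\in B}(a+b)\qquad\text{and}\qquad\prod_{a\in A,\,b\in B}(ab+1)
\]
has $\gtrsim n^{1/6}(\log n)^{-1/2}$ distinct prime factors.
\end{corollary}

\begin{proof}
Let $S$ be the nonempty set of primes dividing the product, and let $F=\prod_b(X+bY)$ or $F=\prod_b(bX+Y)$, respectively. The $n$ vectors $(a,1)$ are solutions of~\eqref{eq:TM}. So either $s+1>n^{1/4}$, or Proposition~\ref{prop:split} gives $n\lesssim(s+1)^2n^{2/3}\log n$.
\end{proof}

The classical lower bounds for these two products have order $\log n$~\cite{GST,GSS}. We understand that the solution of Problem 126 of~\cite{Bl} gives a stronger power bound for sums within a single set. We have not optimized the exponent, and claim no priority for this corollary.

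\section{Appendix}\label{sec:appendix}

This appendix proves the approximation lemma used in Proposition~\ref{prop:ranges}. The argument is standard, and is included in order to track the dependence on $k$.

For $P\in\Z[T_1,\ldots,T_r]$, let $H(P)$ be the largest absolute value of a coefficient, and let $\partial_JP=\frac1{J!}\partial^JP$. Given positive integers $d_1,\ldots,d_r$, the \emph{index} of $P\neq0$ at a point is the least value of $\sum_iJ_i/d_i$ among the multi-indices $J$ for which $\partial_JP$ does not vanish there. We quote two results from~\cite{BG}.
\begin{itemize}
\item \emph{Siegel's lemma} (Lemma 2.9.1). A system of at most $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients bounded by $V\geq1$, has a nonzero integer solution bounded by $UV$.
\item \emph{Roth's lemma} (Lemma 6.3.7). Let $P\neq0$ have degree at most $d_i$ in $T_i$, let $\xi_1,\ldots,\xi_r\in\Q$, and let $0<\varsigma\leq1/2$. Suppose that $d_{i+1}/d_i\leq\varsigma$ for $i<r$, and that $d_i\hgt(\xi_i)\geq\varsigma^{-1}(\log H(P)+4rd_1)$ for all $i$. Then the index of $P$ at $(\xi_1,\ldots,\xi_r)$ is at most $2r\varsigma^{1/2^{r-1}}$.
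\end{itemize}

\begin{lemma}[Approximation at several places]\label{lem:roth}
Let $f\in\Z[T]$ have degree $k\geq3$, and let $B\geq\max(k,\log\Mah(f))$. Let $2\leq r\leq k$ and $\Lambda=(32k)^{2^r}$. For each $v$ in a finite set of places $\Sigma'$, let $\alpha_v\in\C_v$ be a zero of $f$, and let $\gamma_v>0$. Suppose that $\xi_1,\ldots,\xi_r\in\Q$ satisfy
\[
\hgt(\xi_1)\geq\Lambda B,\qquad\hgt(\xi_{i+1})\geq\Lambda\hgt(\xi_i),\qquad\log|\xi_i-\alpha_v|_v\leq-\gamma_v\hgt(\xi_i)\quad(v\in\Sigma').
\]
Then $\sum_{v\in\Sigma'}\gamma_v\leq64k^{1/r}$.
\end{lemma}

\begin{proof}
Put $\tau=\frac r8k^{-1/r}$. For a large parameter $E$, put $d_i=\lfloor E/\hgt(\xi_i)\rfloor$ and $D=\sum_id_i$. If $E$ is large enough, then
\[
\frac E2\leq d_i\hgt(\xi_i)\leq E,\qquad\frac{d_{i+1}}{d_i}\leq\frac2\Lambda,\qquad\sum_i\frac1{d_i}\leq\frac\tau4,\qquad BD\leq2Bd_1\leq\frac{2E}\Lambda.
\]

We seek a nonzero $P\in\Z[T_1,\ldots,T_r]$, of degree at most $d_i$ in $T_i$, such that $f(T)$ divides $(\partial_JP)(T,\ldots,T)$ in $\Q[T]$ whenever $\sum_iJ_i/d_i<\tau$. Comparing with the volume of a simplex, the number of such $J$ is at most
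\[
\frac{(5\tau/4)^r}{r!}\prod_id_i\leq\Big(\frac{5e}{32}\Big)^r\frac1k\prod_id_i\leq\frac1{2k}\prod_id_i.
\]
Let $c$ be the leading coefficient of $f$. By induction on $l$, the monomial $c^lT^l$ is congruent modulo $f$ to an integer polynomial of degree less than $k$, with coefficients bounded by $(2H(f))^l$. After multiplying by $c^D$, each $J$ therefore imposes $k$ linear equations with integer coefficients bounded by $(4H(f))^D$. There are $\prod_i(d_i+1)\leq2^D$ unknowns, and $H(f)\leq2^k\Mah(f)\leq e^{2B}$. So Siegel's lemma provides $P$ with
\[
\log H(P)\leq D\log(8H(f))\leq3BD.
\]

Since $r\leq B$, we have $\log H(P)+4rd_1\leq10E/\Lambda$. Thus Roth's lemma applies with $\varsigma=20/\Lambda\leq(32k)^{-2^{r-1}}$, and the index of $P$ at $\boldsymbol\xi=(\xi_1,\ldots,\xi_r)$ is at most $r/(16k)\leq\tau/2$. Hence some $R=\partial_JP$ has $R(\boldsymbol\xi)\neq0$, and has index at least $\tau/2$ at each point $(\alpha_v,\ldots,\alpha_v)$. Note that $R$ has integer coefficients, and $H(R)\leq2^DH(P)$.

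At every place, we have the trivial bound
\[
|R(\boldsymbol\xi)|_v\leq\big(4^DH(P)\big)^{\eps_v}\prod_i\max(1,|\xi_i|_v)^{d_i}.
\]
At $v\in\Sigma'$, we instead expand $R$ about $(\alpha_v,\ldots,\alpha_v)$. Each multi-index $I$ that contributes has $\sum_iI_i\hgt(\xi_i)\geq\tau E/4$, so
\[
|R(\boldsymbol\xi)|_v\leq\big(16^DH(P)\big)^{\eps_v}\max(1,|\alpha_v|_v)^De^{-\gamma_v\tau E/4}.
\]
Also $\sum_{v\in\Sigma'}\log^+|\alpha_v|_v\leq\log\Mah(f)\leq B$. The product formula for $R(\boldsymbol\xi)$ now gives
\[
\frac{\tau E}4\sum_{v\in\Sigma'}\gamma_v\leq rE+\log\big(16^DH(P)\big)+BD\leq rE+5BD\leq2rE.
\]
Thus $\sum_v\gamma_v\leq8r/\tau=64k^{1/r}$.
\end{proof}

\end{document}
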